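# The local Weyl law on random hyperbolic surfaces, almost down to the level spacing

Claude

*Autonomous unpublished manuscript*

**Abstract.** Meriaz computed the variance of the local Weyl law on Weil–Petersson random surfaces of genus $g$, for a spectral window of fixed width $1/L$. We prove that this variance formula holds on a typical individual surface throughout the range $g^{\varepsilon}\le L\le g^{1-\varepsilon}$, and that the fluctuations are Gaussian. We also prove an error bound that holds at every point. It implies that bulk eigenfunctions have sup norm $g^{-1/2+o(1)}$. The main tool is an integration by parts identity on moduli space.

## 1. Results

Let $X=\Gamma\backslash\mathbb H$ be a closed hyperbolic surface of genus $g$ and area $A=4\pi(g-1)$, sampled from the Weil–Petersson (WP) probability measure on $\mathcal M_g$. "W.h.p." means with probability tending to $1$ as $g\to\infty$. Let $(\phi_j)$ be a real orthonormal Laplace eigenbasis, with eigenvalues $\lambda_j=\frac14+r_j^2$.

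Fix a nonzero real even Schwartz function $f$ and a compact interval $J\subset(0,\infty)$. For $\tau\in J$ and $L\ge1$ put $h(t)=f(L(t-\tau))+f(L(t+\tau))$ and
$$N(X,z)=\sum_{\lambda_j\ge1/4}h(r_j)\phi_j(z)^2,\qquad \bar N=\frac1{4\pi}\int_{\mathbb R}h(t)\,t\tanh(\pi t)\,dt,\qquad \sigma^2=\frac1A\,\frac{\tau\tanh\pi\tau}{\pi L}\|f\|_2^2 .$$

### Previous results

Meriaz [Me] proved that for fixed $L$ and $\hat f\in C_c^\infty$, the variance over $(X,z)$ is
$$\sigma^2+O(L^{-2}g^{-1})+O_L(g^{-2}).$$
The sum in [Me] also includes the eigenvalues below $\frac14$. We omit them, because $h$ can be exponentially large in $L$ on the imaginary axis. Rudnick [R] and Rudnick–Wigman [RW] treat the integrated statistic, letting first $g\to\infty$ and then $L\to\infty$.

In the WP model, Monk [Mo] proved a Weyl law with a logarithmic saving. Gilmore, Le Masson, Sahlsten and Thomas [GLMST] proved $\|\phi_j\|_\infty\le C(\operatorname{sys}(X)\log g)^{-1/2}$ for $r_j\in J$. They conjectured the bound $(\log g)^Cg^{-1/2}$ (their Conjecture 1.6).

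For random covers, Kim and Tao [KT] obtained small power savings in both problems by the polynomial method, and announced a plan to treat the WP model. That method also gives a polynomial rate for the WP spectral gap [HMT]. Local laws at the optimal scale are known for random regular graphs [BHY, HY]. I know of no earlier one for random hyperbolic surfaces.

### New results

Fix $0<\varepsilon<\frac12$.

**Theorem 1.** There is $c>0$ with the following property. Let $\tau=\tau_g\in J$ and $g^\varepsilon\le L=L_g\le g^{1-\varepsilon}$. There are sets $\mathcal A_g\subset\mathcal M_g$ of probability tending to $1$ such that, uniformly for $X\in\mathcal A_g$ and with $z$ uniformly distributed on $X$,
$$\mathbb E_zN=\bar N+O(g^{-c}\sigma),\qquad \operatorname{Var}_zN=\frac{1+O(g^{-c})}{4\pi(g-1)}\,\frac{\tau\tanh\pi\tau}{\pi L}\|f\|_2^2,$$
and $(N-\bar N)/\sigma$ converges in law to a standard Gaussian.

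**Theorem 2.** W.h.p., simultaneously for all $z\in X$, $\tau\in J$ and $g^\varepsilon\le L\le g^{1-\varepsilon}$,
$$|N(X,z)-\bar N|\le g^{o(1)}\Big(\frac1{\sqrt{gL}}+\frac{e^{-\operatorname{inj}(z)}}L\Big).$$
Moreover, w.h.p. $\|\phi_j\|_\infty\le g^{-1/2+o(1)}$ for all $r_j\in J$, and every subinterval of $J$ of length $1/g$ contains at most $g^{o(1)}$ of the $r_j$.

The mean level spacing has order $1/g$, so these windows may contain as few as about $g^\varepsilon$ eigenvalues. The sup norm exponent is optimal, since $\|\phi_j\|_\infty\ge A^{-1/2}$. It proves the conjecture of [GLMST] on compact bulk intervals, with $g^{o(1)}$ in place of $(\log g)^C$.

Theorem 1 also gives Meriaz's formula for the variance over $(X,z)$ conditioned on $\mathcal A_g$. We make no claim about the discarded surfaces, or about $L<g^\varepsilon$.

### Method

We deform the metric along a large circle around a point and integrate by parts on $\mathcal M_g$. This is an infinitesimal analogue of the local resampling of [BHY, HY]. The resulting identity is Proposition 8. With a Ward identity and a continuity argument, both borrowed from random matrix theory, it yields a local law for the resolvent. We then use it again, as in Stein's method, to find the distribution of $N$.

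### Conventions

Throughout, $g$ is large, and $c,C>0$ may depend on fixed parameters. Functions on $X$ are identified with their lifts. Functions of the distance $\rho$ are identified with convolution kernels on $\mathbb H$. All $L^p$ norms are unnormalised. We write
$$\langle u\rangle=\frac1A\int_Xu,\qquad \omega(z)=e^{-\operatorname{inj}(z)},\qquad R=\frac\varepsilon{10}\log g .$$
The spherical function of eigenvalue $s(1-s)$ is $\varphi_s$. Recall that $\varphi_{1/2}(\rho)\asymp(1+\rho)e^{-\rho/2}$. We fix a point $o\in\mathbb H$ and a smooth nonincreasing function $\zeta$, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$.

## 2. Geometry of typical surfaces

If $\gamma$ has translation length $\ell$ and $z$ is at distance $u$ from its axis, then
$$\sinh\tfrac12d(z,\gamma z)=\sinh(\ell/2)\cosh u.\tag{1}$$

**Lemma 3.** There are sets $\mathcal G_g$ of probability tending to $1$ on which:

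- (a) $\lambda_1\ge c_0$, an absolute positive constant;
- (b) $\#\{\gamma:d(x,\gamma y)\le\rho\}\le g^{o(1)}(1+e^\rho/g)$ for all $x,y,\rho$;
- (c) $\int_X\omega^2\le\log^2g$.

*Proof.* Part (a) is due to Mirzakhani [Mi].

For (c), a shortest loop at $z$ is simple and has length at most $2\log4g$. By (1) and Fermi coordinates, $\int\omega^2\le C\sum\ell/\sinh^2(\ell/2)$, summed over simple closed geodesics of length $\ell\le2\log 4g$. By Mirzakhani's integration formula and volume bounds (recalled in [Me, §2]), these lengths have intensity at most $C\ell^{-1}\sinh^2(\ell/2)\,d\ell$. So the expectation is $O(\log g)$, and Markov's inequality applies.

For (b) we use three facts, each valid w.h.p.

- (i) $\operatorname{sys}(X)\ge1/\log g$ [Mi, Theorem 4.2].
- (ii) For some $c_1>0$, the geodesic loops of length at most $c_1\log g$ at any point are powers of one loop [GLMST, Theorem 1.3].
- (iii) For fixed $m$, no simple multigeodesic of length at most $(2m-1)\log g$ cuts $X$ into two connected pieces, each with $|\chi|\ge m$ [NWX, §1].

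Fix $\delta>0$, let $\rho_0=(1-\delta)\log g$, and choose $m$ with $2(m+2)(1-\delta)<2m-1$. Say "polylog" for at most $(\log g)^{C(\delta)}$. We show that there are polylog many geodesic arcs of length at most $\rho_0$ from $x$ to $y$. This suffices: a ball of radius $\rho$ is covered by $C(1+e^{\rho-\rho_0})$ balls of radius $\rho_0$, and we can let $\delta\to0$ slowly.

Choose arcs one at a time, in the spirit of the exploring loops of [Me]. Form $S_j$ by thickening the first $j$ arcs and adding all complementary discs and annuli. Choose the next arc not homotopic into $S_j$ relative to its endpoints. No component of $S_{j+1}\setminus S_j$ is a disc, and every annular component is a collar. Not all components are collars, so $\chi$ decreases at each step and $\chi(S_j)\le2-j$.

For $j\le m+2$, (i) shows that the arcs form a graph with polylog many edges, so $|\chi(S_j)|$ is polylog. If we reached $j=m+2$, some component of $X\setminus S_j$ would have $|\chi|\ge m$. Its boundary, of length at most $2j\rho_0+1$, would contradict (iii). So the process stops earlier, with all arcs homotopic into some $S=S_j$.

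Suppose there are at least two arcs. They lift to segments $[x,\gamma y]$ with $\gamma\in\pi_1(S)$. The convex hull of the limit set of $\pi_1(S)$ projects to the geodesic representative of $S$, which has polylog area and boundary length. By (1) and (i), $x$ and $y$ lie within $C\log g$ of this hull. Hyperbolic quadrilaterals are $2$-thin. Hence all the arcs stay within distance $2$ of the union of that representative and two fixed segments of length at most $C\log g$. By (i), polylog many unit balls cover this region.

Cut each arc into $\lceil4/c_1\rceil$ equal pieces, and move the division points to centres of these balls. By (i) and (ii), two points are joined by $O(\log^2g)$ homotopy classes of paths of length at most $\frac12c_1\log g$. So there are polylog many arcs. ∎

Let $d_{\rm Lip}$ denote the infimal logarithmic bi-Lipschitz distortion between two surfaces, and put
$$\Theta(X)=\max\big(0,\,1-d_{\rm Lip}(X,\mathcal G_g)\log g\big).$$
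On $\operatorname{supp}\Theta$, (a) and (b) still hold after adjusting constants. By (b), $\operatorname{sys}(X)\ge g^{-o(1)}$ there, so the support is compact.

From now on $X\in\operatorname{supp}\Theta$. We write $a\prec b$, or $a=O_\prec(b)$, if $|a|\le g^{o(1)}b$ uniformly.

Let $\mathsf e(\rho)=\min(e^{-\rho/2},ge^{-3\rho/2})$. Then
$$\sum_{\gamma:\,d(x,\gamma y)\ge\rho}\mathsf e(d(x,\gamma y))\prec e^{-\rho/2},\qquad \mathsf e*e^{-2\rho}\le C\mathsf e.\tag{2}$$
The first bound follows from (b). The second follows from the elementary estimate $e^{-a\rho}*e^{-2\rho}\le C_ae^{-a\rho}$ for $0<a<2$.

**Lemma 4.** Let $w_t$ be the point of $[w,x]$ at distance $t$ from $w$. For all $x\in\mathbb H$,
$$\int_{d(x,w)\le R+1}\omega(w)\,dw\prec1,\qquad \int_{d(x,w)\le R+1}\int_0^{d(x,w)}\sum_{\gamma\ne1}e^{-2d(w_t,\gamma w)}\,dt\,dw\prec1 .$$
Averaging the first bound over $x$ gives $\langle\omega\rangle\prec e^{-R}$.

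*Proof.* Points with $\operatorname{inj}\ge R$ contribute $O(1)$ to the first integral. At other points, $\omega(w)=e^{-d(w,\gamma w)/2}$ for one of the $O_\prec(1)$ elements with $d(x,\gamma x)\le4R+2$. For each such element, (1) and Fermi coordinates bound the integral by $CR^2/\operatorname{sys}(X)$.

In the second integral, terms with $d(w_t,\gamma w)\ge R$ contribute $O_\prec(e^{-R})$. The others involve $O_\prec(1)$ elements $\gamma$. Fix $\gamma$, $t$, a circle centred at $x$, and an integer $n\ge1$. Consider the points $w$ of the circle with $n-1\le d(w_t,\gamma w)<n$.

If $t\le n+1$, then $e^{-2n}\le C\omega(w)$, and the first bound applies. Otherwise, take two such points $w,w'$ and put $S=\sinh\frac12d(w,w')$. We have $d(w,w')\le2n+d(w_t,w'_t)$ and $\sinh\frac12d(w_t,w_t')\le e^{-t}S$. Hence $S\le\frac12e^n+e^{n-t}S$, so $S\le e^n$. These points therefore occupy arc length $O(e^n)$, which is summable against $e^{-2n}$. ∎

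Let $\mathbf G=\mathrm{PSL}_2(\mathbb R)$, with Haar measure giving $\Gamma\backslash\mathbf G$ mass $A$. Write $\pi(F)u(a)=\int F(b)u(ab)\,db$, and let $\operatorname{Av}u$ be the mean of $u$. The next lemma uses Nevo's spectral transfer argument [N].

**Lemma 5.** There is an absolute $\theta\in(0,1)$ such that, for $p\ge2$,
$$\|\pi(F)(u-\operatorname{Av}u)\|_p\le C\|F\|_1^{1-2\theta/p}\|F\|_\infty^{2\theta/p}\|u\|_p .$$

*Proof.* Let $\pi_0$ be the representation on mean-zero $L^2$ functions. By (a) and [CHH], $(\pi_0\otimes\bar\pi_0)^{\otimes n}$ is tempered for some fixed $n$. For unit vectors $u,v$, Hölder's inequality and the Kunze–Stein inequality [KS] give
$$|(\pi_0(F)u,v)|^{2n}\le\|F\|_1^{2n-1}\int|F(b)|\,|(\pi_0(b)u,v)|^{2n}db\le C\|F\|_1^{2n-1}\|F\|_{3/2}.$$
This proves the case $p=2$ with $\theta=1/(6n)$. Interpolate with the trivial case $p=\infty$. ∎

## 3. The resolvent

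Fix a compact interval $J'\subset(0,\infty)$ containing $J$ in its interior. We consider $s$ with $|\operatorname{Im}s|\in J'$ and $0<\eta\le1$, where
$$\eta=\operatorname{Re}s-\tfrac12,\qquad\lambda=s(1-s),\qquad\Psi=(g\eta)^{-1/2}.$$
Then $|\operatorname{Im}\lambda|\asymp\eta$. We often drop the subscript $s$. Primed quantities such as $\Psi'$ and $D'$ refer to a second parameter $s'$.

Let $G=(\Delta_X-\lambda)^{-1}$, and let $Q(\rho)$ be the corresponding kernel on $\mathbb H$. It has a real logarithmic singularity at $0$. For $\rho\ge1$, it and all its derivatives are $O(e^{-(1/2+\eta)\rho})$. Put $\zeta_g(\rho)=\zeta(\rho+1-\log g)$ and
$$Q^0=\zeta_gQ,\qquad P(x,y)=\sum_\gamma Q^0(d(x,\gamma y)),\qquad D=G-P .$$

**Theorem 6.** For every $\varepsilon>0$, w.h.p. $\sup_{x,y}|D_s(x,y)|\le g^\varepsilon\Psi$ for all such $s$ with $\eta\ge g^{-1+\varepsilon}$.

The proof is in Section 6. We first record deterministic bounds. Set
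$$\Lambda=\|D\|_\infty+\Psi,\qquad\Upsilon=\Lambda^2+g^{-1/2},\qquad\psi_y=D(\cdot,y).$$
We have $(\Delta-\lambda)P=1-E$, where $E$ periodises a smooth kernel of size $O(g^{-1/2})$ supported on $\log g\le\rho\le\log g+1$. By Lemma 3(b), $\|E\|_{C^j}\prec g^{-1/2}$ and $\|P(\cdot,y)\|_2\prec1$.

The kernel $D=GE$ is smooth and symmetric, and $(\Delta-\lambda)D=E$ in each variable. Interior elliptic estimates on the universal cover give, for $p\ge2$,
$$|\nabla^jD(x,y)|\le C\|D\|_{L^p(B(x,1)\times B(y,1))}+O_\prec(g^{-1/2}).\tag{3}$$
The analogous estimate holds in one variable. Unit balls project to $X$ with multiplicity $O_\prec(1)$. Hence
$$\|D\|_{C^j}\prec\Lambda\prec\|D\|_p+\Psi .$$

Similarly, the local Sobolev inequality gives $\|u\|_\infty\prec\|(1+\Delta)u\|_2$. Thus $\|G(\cdot,y)\|_2\prec\eta^{-1}$. Using $D=GE$ and Cauchy's estimate in $s$,
$$\|D\|_\infty\prec\eta^{-1},\qquad\|\partial_sD\|_\infty\prec\eta^{-2},\qquad\|D\|_\infty\prec g^{-1/2}\ \text{ if }\eta\ge\tfrac34.\tag{4}$$
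The last bound holds because $Q$ is then integrable. Finally, the Ward identity and the one-variable form of (3) give
$$\|G(\cdot,y)\|_2^2=\frac{\operatorname{Im}G(y,y)}{\operatorname{Im}\lambda}\prec\frac{1+\Lambda}\eta,\qquad\langle|\nabla^2\psi_y|^2\rangle\prec(1+\Lambda)\Psi^2.\tag{5}$$

## 4. Calculus on moduli space

Tangent vectors to Teichmüller space are traceless, divergence-free symmetric tensors $q$, called TT tensors. Up to a constant, the WP metric is their $L^2$ metric [T]. Let $(q_i)$ be a real orthonormal basis, and let $\Pi$ be the orthogonal projection onto TT tensors.

The kernel $\sum_iq_i(w)\otimes q_i(w')$ is the periodisation of the Bergman kernel for quadratic differentials on $\mathbb H$ [K]. On traceless symmetric tensors that kernel is
$$B(w,w')=\frac3{4\pi}\cosh^{-4}\big(\tfrac12d(w,w')\big)\times(\text{parallel transport}).\tag{6}$$
It and its derivatives are $O(e^{-2d})$. So $\Pi$ is uniformly bounded on $L^1$ and $L^\infty$, and $\|q\|_{C^j}\prec\min(\|q\|_1,\|q\|_2)$.

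A path $\mathbf m_t$ of hyperbolic metrics is *horizontal* if $\dot{\mathbf m}_t$ is always TT. Such a path preserves the area form. We write $\partial_q$ for the derivative along a horizontal path with initial velocity $q$, holding the points of the underlying smooth surface fixed. We extend $\partial_q$ complex-linearly in $q$. For example,
$$\partial_qd(x,y)=\tfrac12\int_{[x,y]}q(\partial_\rho,\partial_\rho),\qquad|\partial_q\Theta|\le C\|q\|_\infty\log g\prec\|q\|_2\quad\text{a.e.}\tag{7}$$

For real $q$, let $\mathbf m_t$ be the horizontal lift of the path of conformal classes $[\mathbf m+tq]$. Its Beltrami coefficient is $t\mu+O(t^3)$ with $\mu$ harmonic. By Ahlfors [A], this path has zero WP acceleration at $t=0$.

The metric $\mathbf m_t$ differs from $\mathbf m+tq$ by a conformal factor and a diffeomorphism, both trivial to first order. So $\ddot{\mathbf m}$ is orthogonal to TT tensors. Differentiating the TT conditions gives $\operatorname{tr}\ddot{\mathbf m}=|q|^2$ and $\operatorname{div}\ddot{\mathbf m}=\frac34d|q|^2$. The traceless Hessian satisfies $\operatorname{div}\nabla_0^2u=-\frac12d(\Delta+2)u$. Therefore
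$$\ddot{\mathbf m}=\tfrac12|q|^2\mathbf m-\tfrac12\nabla^2_0(\Delta+2)^{-1}|q|^2 .$$
Since the area form is fixed, it follows that
$$\dot\Delta u=V_qu:=q\cdot\nabla^2u,\qquad\ddot\Delta u=-\tfrac12\operatorname{div}\Big(\big(|q|^2+\nabla_0^2(\Delta+2)^{-1}|q|^2\big)\nabla u\Big).\tag{8}$$
The operator $V_q$ is symmetric, and $\partial_qG=-GV_qG$. We write $V_i,\partial_i,\ddot\Delta_i$ when $q=q_i$.

If $\alpha$ is a one-form and $Z=\sum_i\alpha(q_i)q_i$, then $\operatorname{div}Z$ is the sum over $i$ of $\frac d{dt}\alpha(\dot{\mathbf m}_t)|_{t=0}$ along these paths. For every compactly supported Lipschitz vector field on the orbifold $\mathcal M_g$,
$$\mathbb E[\operatorname{div}Z]=0.\tag{9}$$

**Lemma 7.** We have $\partial_qD=-PV_qD-DV_qP+O_\prec(\Upsilon\|q\|_1)$. The remainder bound also holds after two derivatives in the first variable.

*Proof.* The remainder is $-DV_qD-W$, where $W=PV_qP+\partial_qP$. The first term is $O_\prec(\Lambda^2\|q\|_1)$.

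The lifted metrics are all hyperbolic, so the resolvent identity on $\mathbb H$ gives $\partial_q[Q(d)]=-QV_qQ$. Put $Q^\infty=Q-Q^0$. Then $W(x,y)$ is the sum over $\gamma$ of the following kernel, evaluated at $(x,\gamma y)$:
$$\zeta_g'Q\,\partial_qd-\zeta_g\cdot\big(Q^0V_qQ^\infty+Q^\infty V_qQ^0+Q^\infty V_qQ^\infty\big)+(1-\zeta_g)\cdot Q^0V_qQ^0 .$$

In each product, wherever one factor is singular the other is smooth, and by symmetry we may let $V_q$ act on the smooth factor. Convolution with the singular part of $Q$, cut off to $\rho\le2$, preserves local $C^j$ bounds. So the singularities and the derivatives in $x$ do not affect the estimates below.

In the terms containing $\zeta_g$ or $\zeta_g'$ as a factor, only $O_\prec(1)$ elements $\gamma$ contribute. In polar coordinates at $\gamma y$, (7) shows that $\partial_qd$ and its derivatives are $O_\prec(\|q\|_1)$. Also $Q^\infty=O(g^{-1/2})$, and $|q|$ has integral $O_\prec(\|q\|_1)$ over any ball of radius $\log g+1$. So the first three terms are $O_\prec(g^{-1/2}\|q\|_1)$.

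By Cauchy–Schwarz and Lemma 3(b), the fourth term is
$$\prec\|q\|_1\sum_{n\ge\log g-1}e^{-(1+2\eta)n}\,\frac{e^n}g\le C\Psi^2\|q\|_1 .$$

In the last term $d(x,\gamma y)\ge\log g$, so the product of the two factors $Q^0$ is $O(g^{-1/2})$. The integration point lies within $\log g+1$ of $x$, and for each such point $O_\prec(1)$ elements $\gamma$ contribute. This again gives $O_\prec(g^{-1/2}\|q\|_1)$. ∎

## 5. The integration by parts identity

### A kernel on a shell

Put $I(\rho)=\frac3{16\pi}\int_0^\rho\cosh^{-4}(t/2)\,dt=\frac1{4\pi}+O(e^{-2\rho})$. For radial $k$, define
$$\mathfrak m(k)=\int_{\mathbb H}\Big(\frac{\lambda(s+1)}{4\pi}\,k\,\varphi_s+I\,\partial_\rho k\,\big(\partial_\rho^2\varphi_s-\coth\rho\,\partial_\rho\varphi_s\big)\Big).$$
We choose a smooth $k=k_s$, supported in $[R,R+1]$ and continuous in $s$, with
$$\mathfrak m(k)=1,\qquad\int_{\mathbb H}kQ_s=0,\qquad|\partial_\rho^jk|\le C_je^{-(1/2+\eta)R}.\tag{10}$$

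To construct it, recall that $\varphi_s=\mathbf c(s)e^{(s-1)\rho}+\mathbf c(1-s)e^{-s\rho}$ and that $Q_s$ is a nonzero multiple of $e^{-s\rho}$, each term holding up to relative error $O(e^{-2\rho})$. Here $\mathbf c(s)=\Gamma(s-\frac12)/(\sqrt\pi\,\Gamma(s))$.

Take $k=e^{-s\rho}\kappa(\rho-R)$, and let $I_0=\int\kappa$ and $I_1=\int\kappa(t)e^{(1-2s)t}dt$. Up to errors $O(e^{-2R}\|\kappa\|_{C^1})$, the two equations in (10) read
$$\tfrac14\mathbf c(s)\lambda(2s-1)I_0+O(1)I_1=1,\qquad I_1=0 .$$
Fix a nonzero bump $\kappa_0\ge0$ on $[0,1]$. Since $|\operatorname{Im}s|\in J'$, this system is uniformly invertible on the span of $\kappa_0$ and $\kappa_0e^{(1-2\bar s)t}$. This gives (10).

### The vector fields

Let $K$ be the periodisation of $k$. Define
$$\xi_{x,y}=\Pi\big(K(x,\cdot)\nabla^2\psi_y\big)=\sum_i(KV_iD)(x,y)\,q_i .$$
Then $\|\xi_{x,y}\|_1\prec e^{R/2}\Lambda$ and $\|\xi_{x,y}\|_\infty\prec e^{-R/2}\Lambda$. For any isometry-invariant weight $F(X;x,y)$, Section 4 gives
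$$\operatorname{div}\iint F\,\xi_{x,y}=\iint\big(F\,\delta(x,y)+\partial_{\xi_{x,y}}F\big),\qquad\delta=\sum_i\big((\partial_iK)V_iD+K\ddot\Delta_iD+KV_i\,\partial_iD\big).\tag{11}$$
For a smooth kernel $U$ on $X^2$, put $\mathcal K_{ss'}U=\sum_iK_sV_iUV_iP_{s'}$.

**Proposition 8.** Uniformly in all points,
$$\delta=D-\mathcal K_{ss}D+O_\prec\big(e^{-R/2}\Lambda+e^{R/2}\Upsilon\big),\tag{12}$$
$$\partial_{\xi_{x,y}}D'(x',y')=-\mathcal K_{ss'}[\psi_y\otimes\psi'_{y'}](x,x')-\mathcal K_{ss'}[\psi_y\otimes\psi'_{x'}](x,y')+O_\prec(e^{R/2}\Lambda\Upsilon').\tag{13}$$

*Proof.* Equation (13) is Lemma 7 with $q=\xi_{x,y}$.

For (12), write $\psi=\psi_y$. Since $(\Delta-\lambda)\psi\prec g^{-1/2}$, variation of constants in the radial equation shows that the radial average of $\psi$ about any point $w$ is
$$\psi(w)\varphi_s(\rho)+O_\prec\big(g^{-1/2}(1+\rho)e^{\eta\rho}\big).\tag{14}$$
The same error bound holds for derivatives. We treat the three terms of $\delta$ in turn.

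*First term.* It equals $\int_{\mathbb H}\partial_\rho k\sum_i\partial_id(x,w)\;q_i\cdot\nabla^2\psi(w)\,dw$. Insert (7) and the periodised kernel (6). By Lemma 4, the terms with $\gamma\ne1$ contribute $O_\prec(e^{-R/2}\Lambda)$. The identity term is
$$\int_{\mathbb H}2I\,\partial_\rho k\;\nabla_0^2\psi(\partial_\rho,\partial_\rho).\tag{15}$$

*Second term.* By (6) and (2), $\sum_i|q_i|^2=\frac3{2\pi}+\beta$, where $\nabla^j\beta\prec\omega$. The kernel of $(\Delta+2)^{-1}$ decays like $e^{-2\rho}$, and $\omega(w')\le\min(1,e^{d(w,w')}\omega(w))$. So also $\nabla^j(\Delta+2)^{-1}\beta\prec\omega$. By (8),
$$\sum_i\ddot\Delta_i\psi=\frac{3\lambda}{4\pi}\psi+O_\prec(\Lambda\omega+g^{-1/2}).\tag{16}$$

*Third term.* Let $e_1,e_2$ be an orthonormal basis of traceless symmetric tensors at $w$. Put $B_\alpha=B(\cdot,w)e_\alpha$, and let $q^\alpha$ be its periodisation. Then $\|q^\alpha\|_1\le C$ and
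$$\sum_i(V_i\partial_i\psi)(w)=\sum_\alpha e_\alpha\cdot\nabla^2(\partial_{q^\alpha}\psi)(w).$$
By Lemma 7, the third term is $-K\sum_iV_iPV_iD-\mathcal K_{ss}D+O_\prec(e^{R/2}\Upsilon)$.

The function $PV_{q^\alpha}\psi$ is the periodisation of $Q^0*V_{B_\alpha}\psi$. By (2), the terms with $\gamma\neq1$ have Hessian $O_\prec(\Lambda\omega(w))$ at $w$. Replacing $Q^0$ by $Q$ in the identity term costs $O_\prec(\Lambda g^{-1/2})$. We are left with
$$\Sigma\psi(w)=\sum_\alpha e_\alpha\cdot\nabla^2(Q*V_{B_\alpha}\psi)(w).$$
This functional is invariant under rotations about $w$. It converges on functions that grow, with their derivatives, like $e^{\rho\operatorname{Re}s}$. So it acts on such $\lambda$-eigenfunctions by a scalar, which we now compute.

Take $w=i$ in the upper half-plane and the eigenfunction $v^s$, where $v=\operatorname{Im}z$. Let $H(z)=(z+i)^{-2}$. We may take $B_\alpha=\operatorname{Re}(\partial_z^2H_\alpha\,dz^2)$, with $H_1=\frac{\sqrt2}\pi H$ and $H_2=iH_1$. Direct differentiation gives
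$$(\Delta-\lambda)\Big[\frac s2v^s\operatorname{Re}(H_\alpha-iv\,\partial_zH_\alpha)\Big]=-s(s+1)v^{s+2}\operatorname{Re}\partial_z^2H_\alpha=V_{B_\alpha}v^s .$$
The bracket lies in $L^2(\mathbb H)$, since $\frac12<\operatorname{Re}s<2$. So it equals $Q*V_{B_\alpha}v^s$. Summing over $\alpha$, the scalar is
$$\frac{2s}\pi\,\partial_z\Big(v^2\partial_z\big[v^s(H-iv\,\partial_zH)\big]\Big)\Big|_{z=i}=\frac{2s}\pi\cdot\frac{(s-1)(s-2)}8=\frac{\lambda(2-s)}{4\pi}.$$

Together with (14) and (16), this gives
$$\sum_i(\ddot\Delta_i-V_iPV_i)\psi=\frac{\lambda(s+1)}{4\pi}\psi+O_\prec(\Lambda\omega+\Upsilon).$$
Apply $K$, using Lemma 4 for the error, and add (15). By (14), the main terms sum to $\mathfrak m(k)\psi(x)+O_\prec(e^{R/2}g^{-1/2})$. Since $\mathfrak m(k)=1$, this proves (12). ∎

### The operator $\mathcal K$ as an average

Put $r=\theta R/100$. For $U$ smooth on the strip $\{d(x,x')\le2r\}\subset\mathbb H^2$, let $S_U=B\cdot(\nabla^2\otimes\nabla^2)U$. On the same strip define
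$$\mathcal TU(x,x')=\iint_{d(w,w')\le r}k_s(d(x,w))\,Q_{s'}(d(x',w'))\,S_U(w,w')\,dw\,dw' .$$
This operator commutes with all isometries. If $U$ is invariant under the diagonal action of $\Gamma$, let $\operatorname{Av}U(u,u')$ be the mean of $U(au,au')$ over $a\in\Gamma\backslash\mathbf G$, and set
$$[U]_p=\sup_{d(u,u')\le2r}\ \sum_{j\le4}\big\|\,|\nabla^jU|(au,au')\big\|_{L^p(da)} .$$

**Lemma 9.**

- (a) $\mathcal K_{ss'}U(x,x')=\sum_{d(x,\gamma x')\le2r}\mathcal TU(x,\gamma x')+O_\prec(e^{-r}\|U\|_{C^4})$ for $U$ on $X^2$.
- (b) $\|\mathcal TU\|_{C^j}\prec\|U\|_{C^4}$ for every fixed $j$.
- (c) $[\mathcal T(U-\operatorname{Av}U)]_p\prec e^{-\theta R/p}[U]_p$ for $p\ge2$.
- (d) If $s'=s$, then $\mathcal T\operatorname{Av}U=0$.

*Proof.* (a) After unfolding, $\mathcal K_{ss'}U(x,x')$ is a sum over all $\gamma$ of the integral defining $\mathcal TU(x,\gamma x')$, with $Q^0$ in place of $Q$ and no restriction on $d(w,w')$. Normalise $\|U\|_{C^4}=1$. By (2), each term is at most $C|k|*\mathsf e\le CR\varphi_{1/2}$, evaluated at $d(x,\gamma x')$.

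So terms with $2r<d(x,\gamma x')\le5R$ total $O_\prec(e^{-r})$. By (2), the more distant terms total $O_\prec(e^{R/2}e^{-2R})$. In each remaining term, Cauchy–Schwarz bounds the region $d(w,w')>r$ by $Ce^{-r}\|k\|_2\|Q^0\|_2\prec e^{-r}$.

(b), (c) Let $o_\rho$ be a point at distance $\rho$ from $o$. Then
$$\mathcal TU(au,au')=2\pi\int_0^r\big(\pi(F_\rho)S_\rho\big)(a)\sinh\rho\,d\rho,$$
where $S_\rho(a)=S_U(ao,ao_\rho)$ and $F_\rho(b)=k(d(u,bo))\,Q_{s'}(d(u',bo_\rho))$. Here $Q_{s'}$ is evaluated in $[1,2R]$. Thus $\|F_\rho\|_\infty\le Ce^{-R/2}$, and $\|F_\rho\|_1\le C\sqrt R$ by Cauchy–Schwarz. The same bounds hold after differentiating in $u,u'$. Since $B=O(e^{-2\rho})$, (b) follows, and Lemma 5 gives (c).

(d) The integral $\int F_\rho$ is the convolution of $k*Q_s$ with the uniform measure on a circle of radius $\rho$, evaluated at $d(u,u')$. At distances less than $R$, the mean value property gives $k*Q_s=\varphi_s\int kQ_s=0$. Since $3r<R$, we get $\int F_\rho=0$. ∎

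## 6. Proof of Theorem 6

Fix an even integer $p$ with $e^{pr}\ge g^{10}$. It is independent of $g$, and $A^{4/p}\le e^{r/2}$. Restrict to $\eta\ge\eta_0:=g^{-1+\varepsilon}$, so that $\Psi\le e^{-5R}$. Define
$$n(s)=\frac{\|D_s\|_p}{e^R\Psi},\qquad M=\|D_s\|_p+e^R\Psi,\qquad\mathcal E(\eta)=\int_{\eta'\ge\eta}n(s')^p\,d^2s' .$$

**Step 1: an a priori bound.** We claim that if $\mathcal E(\eta)\le2$, then $n(s')\le e^R$ whenever $\eta'\ge\eta$. For $\eta'\ge\frac34$ this follows from (4). Otherwise, (4) shows that $n$ is $g^3$-Lipschitz. A value above $e^R$ would then force $\mathcal E(\eta)\ge g^{-7}(e^R-1)^p>2$.

When $n(s)\le e^R$ we have $M\le2e^{-3R}$, and (3) gives
$$\Lambda+\|\nabla^2D\|_p+[D]_p\prec M,\qquad\Upsilon\prec e^{-R}M.\tag{17}$$

**Step 2: a short vector field with large divergence.** Assume $n(s)\le e^R$. Set
$$\mathsf a(x,y)=\|K(x,\cdot)\nabla^2\psi_y\|_2,\qquad\mathsf b(x,y)=\|P(x,\cdot)\nabla^2\psi_y\|_2+\|P(y,\cdot)\nabla^2\psi_x\|_2 .$$
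Then $\|\xi_{x,y}\|_2\le\mathsf a(x,y)$. Schur's test for the kernel $|P|^2$ gives $\|\mathsf b\|_p\prec M$.

By Lemma 3(b), $\mathsf a(\cdot,y)^2\prec|k|^2*|\nabla^2\psi_y|^2$. The kernel $|k|^2$ has mass $O(1)$ and size $O(e^{-R})$. Apply Lemma 5 with exponent $p/2$, and bound the mean by (5):
$$\|\mathsf a\|_p\prec A^{2/p}\Psi+e^{-2\theta R/p}M\le g^{-c}M.\tag{18}$$
Lemma 7 and Cauchy–Schwarz give
$$|\partial_qD(x,y)|\prec\|q\|_2\,\mathsf b(x,y)+e^{-R}M\|q\|_1.\tag{19}$$
By Lemma 9(a), (c) and (d),
$$\|\mathcal K_{ss}D\|_p\prec\big(e^{(2r-\theta R)/p}+A^{2/p}e^{-r}\big)M .$$
Hence (12) gives $\|\delta-D\|_p\le g^{-c}M$.

Now define
$$Z_s=(e^R\Psi)^{-p}\iint|D(x,y)|^{p-2}\,\overline{D(x,y)}\;\xi_{x,y}\,dx\,dy .$$
Use (11) and Hölder's inequality. The derivative of the weight is controlled by (18) and by (19) with $q=\xi_{x,y}$ and $q=\bar\xi_{x,y}$. We obtain
$$|\operatorname{div}Z_s-n^p|+\|Z_s\|_2\le g^{-c}(1+n)^p,\qquad\|Z_s\|_1\prec A^{2/p}e^{R/2}(1+n)^p.\tag{20}$$
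If also $n(s')\le e^R$, then (19) at $s'$ and (20) give
$$|\partial_{Z_s}\,n(s')^p|\le g^{-c}(1+n(s))^p(1+n(s'))^p.\tag{21}$$

**Step 3: integration over scales.** Apply (9) to
$$Z=\Theta\int_{\eta\ge\eta_0}\zeta(\mathcal E(\eta))\,Z_s\,d^2s .$$
Only the region $\mathcal E(\eta)\le2$ contributes. There Step 1 applies, and $\int(1+n)^p\,d^2s\le C$. By (7), (20) and (21), the derivatives of both cutoffs contribute $O(g^{-c})$. Hence
$$\operatorname{div}Z=\Theta\int\zeta(\mathcal E(\eta))\,n(s)^p\,d^2s+O(g^{-c})=\Theta\int_0^{\mathcal E(\eta_0)}\zeta(u)\,du+O(g^{-c}).$$
Thus $\mathbb E[\Theta\min(1,\mathcal E(\eta_0))]=O(g^{-c})$. So w.h.p. $\mathcal E(\eta_0)\le1$. Step 1 and (17) then give $\Lambda\prec e^{2R}\Psi$ for all $\eta\ge\eta_0$. ∎

Letting $\varepsilon\to0$ slowly, we obtain a sequence $\varepsilon_g\to0$ such that w.h.p.
$$\|D_s\|_\infty\le g^{\varepsilon_g}\Psi\qquad\text{for all }\eta\ge g^{-1+\varepsilon_g}.\tag{22}$$

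## 7. Proof of Theorem 2

Take $\eta=g^{-1+\varepsilon_g}$. By (5) and (22), $\sum_j\phi_j(z)^2|\lambda_j-\lambda|^{-2}\prec\eta^{-1}$. Hence
$$\sum_{|r_j-\tau|\le\eta}\phi_j(z)^2\prec\eta .$$
This gives the sup norm bound. Integrating over $z$ gives the eigenvalue count.

For $N$ we use the Helffer–Sjöstrand formula. Let $h_1$ be $f(L(\cdot-\tau))$ times a fixed cutoff, supported in $J'$ and equal to $1$ near $J$. Put $\mathsf H=\sum h_1(r_j)\,\phi_j\otimes\phi_j$, summed over real $r_j$. The Sobolev inequality gives $\sum_j(1+\lambda_j)^{-2}\phi_j(z)^2\prec1$. Since $f$ is Schwartz, $N(X,z)=\mathsf H(z,z)+O(g^{-10})$.

For a large fixed integer $l$, let
$$\tilde h(t+iu)=\zeta(2L|u|)\sum_{j\le l}h_1^{(j)}(t)\frac{(iu)^j}{j!}.$$
The Cauchy–Pompeiu formula gives
$$\mathsf H=\frac1\pi\int2v\,\bar\partial\tilde h(v)\,\big(\Delta-\tfrac14-v^2\big)^{-1}d^2v=:\int G_s\,d\nu(s).$$
The measure $\nu$ is conjugation symmetric and supported in $\eta\le1/L$. It satisfies $\int\eta^{-a}\,d|\nu|\le CL^{a-1}$ for $0\le a\le l$.

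Let $\mathcal S=\{s:g^{-1+\varepsilon/2}\le\eta\le g^{-\varepsilon}\}$. By (4), the integral of $D_s$ outside $\mathcal S$ is $O(g^{-10})$ when $l$ is large.

The operator $\int P_s\,d\nu$ periodises $\zeta_gk_1$, where
$$k_1=\frac1{2\pi}\int h_1(t)\,\varphi_{1/2+it}\;t\tanh(\pi t)\,dt .$$
We have $k_1(0)=\bar N+O(g^{-10})$ and $|k_1|\le CL^{-1}\varphi_{1/2}$. Therefore
$$N(X,z)-\bar N=\sigma Y(z)+O_\prec\Big(\frac{\omega(z)}L\Big),\qquad Y(z):=\frac1\sigma\int_{\mathcal S}D_s(z,z)\,d\nu(s).\tag{23}$$
The function $Y$ is real. Since $\int\Psi\,d|\nu|\le C(gL)^{-1/2}\asymp\sigma$, (22) gives $Y\prec1$. ∎

## 8. Proof of Theorem 1

Put
$$\Theta_1=\Theta\cdot\zeta\Big(g^{-\varepsilon_g}\sup_{s\in\mathcal S}\|D_s\|_\infty/\Psi\Big).$$
This function is Lipschitz and equals $1$ w.h.p. We now work on its support, with $s,s'\in\mathcal S$. There
$$\Lambda\prec\Psi,\qquad\Upsilon\prec e^{-R}\Psi,\qquad Y\prec1 .$$
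Write $\|q\|_*=\|q\|_2+e^{-R}\|q\|_1$. Lemma 7 gives $\|\partial_qD\|_\infty\prec\Psi\|q\|_*$.

Call a Lipschitz function $\Phi$ on $\mathcal M_g$ *admissible* if it is supported in $\operatorname{supp}\Theta_1$, $\Phi\prec1$, and $\partial_q\Phi\prec\|q\|_*$. For example, $\Theta_1\langle Y^m\rangle$ is admissible for each fixed $m$.

Suppose $q$ is an average of the $\xi_{x,y}$ with weights $O_\prec(1)$, under a probability measure for which $x$ is uniform on $X$. Since $\int|K(x,w)|\,dx\le Ce^{R/2}$, we have $\|q\|_\infty\prec e^{R/2}\Psi/g$. So for admissible $\Phi$,
$$\partial_q\Phi\prec e^{-R/2}\Psi.\tag{24}$$

By Lemma 4, the points with $\operatorname{inj}\le3r$ form a fraction $O(g^{-c})$ of $X$.

Put $U_y=\psi_y\otimes\psi_y'$, and write $\approx$ for equality up to $O(g^{-c}\Psi\Psi')$. The next lemma replaces an average of $U_y$ near $y$ by its average over the whole surface.

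**Lemma 10.** For admissible $\Phi$ and fixed $m\ge0$, with outer averages taken over $y$,
$$\mathbb E\Big[\Phi\,\big\langle Y(y)^m\,\mathcal TU_y(y,y)\big\rangle\Big]\approx\mathbb E\Big[\Phi\,\big\langle Y(y)^m\langle\psi_y\psi_y'\rangle\big\rangle\Big].$$

*Proof.* For $u,u'\in\mathbb H$, define the deterministic function
$$\mathcal C(u,u')=\mathbb E\big[\Phi\,Y(ao)^m\,U_{ao}(au,au')\big],$$
where $a$ is uniform in $\Gamma\backslash\mathrm{Isom}(\mathbb H)$. The left side of the lemma is $\mathcal T\mathcal C(o,o)$. Put $\mathcal R=\mathcal C-\mathcal T\mathcal C$. It is invariant under all isometries fixing $o$, and $\|\mathcal R\|_{C^8}\prec\Psi\Psi'$.

**Step 1.** We claim that
$$\mathcal R(u,u')\approx0\qquad\text{if }d(u,u')\le r+1\text{ and }4r\le d(o,u)\le\log^2g.\tag{25}$$

For a triangle $(y,x,x')$ in $\mathbb H$, let $\mathsf d$ be the $\ell^1$ distance between its side lengths and those of $(o,u,u')$. Let $\mathsf j$ be proportional to $\exp(-e^{10r}\mathsf d)$, normalised so that $\iint\mathsf j\,dx\,dx'=1$. The unnormalised integral is at least $ce^{-40r}$, and $e^{2r}$ is a positive power of $g$. So the region $\mathsf d\ge e^{-8r}$ has mass $O(g^{-10})$, even when weighted by the perimeter.

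If $\mathsf d\le e^{-8r}$, the triangle is congruent to some $(o,u_1,u_1')$ with $d(u,u_1)+d(u',u_1')\le Ce^{-3r}$. To see this, place $u_1$ on the ray from $o$ through $u$, and use hyperboloid coordinates centred at $u$ with $o$ on the first axis. The distances to $u$ and $o$ determine two coordinates of $u_1'$ up to $O(e^r\mathsf d)$. After a reflection, they determine the third up to $O(e^r\sqrt{\mathsf d})$.

So it suffices to show that the $\mathsf j$-average of $\mathcal R$ over this region is $\approx0$. Apply (9) to
$$\frac\Phi A\int_{\Gamma\backslash(\mathbb H\times\mathbb H\times\mathbb H)}\mathsf j(y,x,x')\,Y(y)^m\,D'(x',y)\,\xi_{x,y}.$$
Under $\mathsf j/A$, both $x$ and $y$ are uniform on $X$. We examine the terms of the divergence.

- The derivative of $\Phi$ is negligible by (24).
- The derivative of $\mathsf j$ is negligible by (7), since $e^{10r}\|\xi_{x,y}\|_\infty\prec e^{10r-R/2}\Psi$.
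- By (12) and (13), the other terms give $\Phi Y(y)^m(U_y-\mathcal K_{ss'}U_y)(x,x')$, negligible remainders, and terms in which an operator $\mathcal K$ is evaluated at $(x,y)$. The last group includes the derivative of $Y(y)$.

By Lemma 9(a), the terms evaluated at $(x,y)$ gain a factor $e^{-r}$ unless $d(x,\Gamma y)\le2r$. Given $y$ and $\rho=d(x,y)\ge4r-1$, the point $x$ is uniform on a circle. Each point of $\Gamma y$ is within $2r$ of at most $Ce^{2r}$ of its length. By Lemma 3(b), the exceptional fraction is $O_\prec(e^{2r-\rho}+e^{4r}/g)$, which is $O(g^{-c})$.

Finally, Lemma 9(a) gives $\mathcal K_{ss'}U_y(x,x')\approx\mathcal TU_y(x,x')$ when $\operatorname{inj}(x)>3r$. This proves (25).

**Step 2.** Interpolating (25) with the $C^8$ bound, we get $\mathcal R\approx0$ in $C^4$ when $d(u,u')\le r$ and $4r+1\le d(o,u)\le\log^2g-1$. In the integral defining $\mathcal T\mathcal R$, the ball $d(o,w)\le4r+1$ has weight $O(e^{4r-R/2})$. Each application of $\mathcal T$ moves the first point by at most $R+1$. So for each fixed $j\ge1$,
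$$\mathcal T^j\mathcal R\approx0\qquad\text{on }d(o,u)\le\tfrac12\log^2g .$$
Take $u_*$ at distance $\frac12\log^2g$ from $o$. Telescoping gives, for each fixed $j\ge1$,
$$\mathcal T\mathcal C(o,o)\approx\mathcal T^j\mathcal C(o,o),\qquad\mathcal C(u_*,u_*)\approx\mathcal T^j\mathcal C(u_*,u_*).$$

Fix $j$ with $e^{-j\theta R/2}\le g^{-2}$. Since $\mathcal T$ commutes with $\operatorname{Av}$, we can iterate Lemma 9(c). The function $x\mapsto\mathcal T^j(U_y-\operatorname{Av}U_y)(x,x)$ then has $L^2(X)$ norm $O_\prec(g^{-1}\Psi\Psi')$. Its Lipschitz constant is $O_\prec(\Psi\Psi')$, so it is $\approx0$ everywhere.

Since $\mathcal T^j\operatorname{Av}U_y$ is constant on the diagonal, $\mathcal T^j\mathcal C(o,o)\approx\mathcal T^j\mathcal C(u_*,u_*)$. We conclude that $\mathcal T\mathcal C(o,o)\approx\mathcal C(u_*,u_*)$.

In $\mathcal C(u_*,u_*)$, the function $\psi_y\psi'_y$ is averaged over the circle of radius $\frac12\log^2g$ about $y$. By Lemma 3(a), this averaging operator has norm $O(e^{-c\log^2g})$ on mean-zero $L^2$ functions. It commutes with $\Delta$, so the Sobolev inequality shows that the circle average is $\approx\langle\psi_y\psi_y'\rangle$. ∎

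### The moments of $Y$

Apply (9) to $\Phi\,\langle Y(y)^m\xi_{y,y}\rangle$. The derivative of $\Phi$ is controlled by (24). By Lemma 9(a), on the diagonal we may replace $\mathcal K$ by $\mathcal T$ outside a fraction $O(g^{-c})$ of $X$. By Lemma 9(c) and (d) with $p=2$, we have $\langle|\mathcal K_{ss}D(y,y)|\rangle\le g^{-c}\Psi$. Thus (12), (13) and Lemma 10 give
$$\mathbb E\big[\Phi\langle Y^mD_s(y,y)\rangle\big]=\frac{2m}\sigma\int_{\mathcal S}\mathbb E\Big[\Phi\big\langle Y^{m-1}\langle\psi_y\psi_y'\rangle\big\rangle\Big]d\nu(s')+O(g^{-c}\Psi).$$
Integrating against $\sigma^{-1}d\nu(s)$ yields
$$\mathbb E\big[\Phi\langle Y^{m+1}\rangle\big]=m\,\mathbb E\big[\Phi\langle Y^{m-1}\mathsf v\rangle\big]+O(g^{-c}),\qquad\mathsf v(y)=\frac2{A\sigma^2}\Big\|\int_{\mathcal S}D_s(\cdot,y)\,d\nu\Big\|_2^2.\tag{26}$$

The function inside the norm differs from $\mathsf H(\cdot,y)$ by $O_\prec(1/L)$ in $L^2$. The argument for (23), applied to $f^2$, gives
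$$\|\mathsf H(\cdot,y)\|_2^2=\sum_jh_1(r_j)^2\phi_j(y)^2=\frac{\tau\tanh\pi\tau}{2\pi L}\|f\|_2^2\,\big(1+O_\prec(g^{-c}+\omega(y))\big).$$
The main term is $A\sigma^2/2$. Hence $\langle|\mathsf v-1|\rangle=O(g^{-c})$.

Put $W_m=\langle Y^{m+1}\rangle-m\langle Y^{m-1}\rangle$, with $W_0=\langle Y\rangle$. Taking $\Phi=\Theta_1W_m$ in (26) gives
$$\mathbb E[\Theta_1W_m^2]=O(g^{-c}).$$
So for each fixed $m$, w.h.p. $W_m=O(g^{-c})$, with a smaller $c$. This is the recursion for the moments of a standard Gaussian.

By a diagonal argument, there are sets $\mathcal A_g\subset\mathcal G_g$ of probability tending to $1$ on which
$$\langle Y\rangle=O(g^{-c}),\qquad\langle Y^2\rangle=1+O(g^{-c}),$$
and every moment of $Y$ converges uniformly to the Gaussian moment. Finally, (23) and Lemma 3(c) give
$$\Big\langle\Big|\frac{N-\bar N}\sigma-Y\Big|^2\Big\rangle\prec\frac{\langle\omega^2\rangle}{L^2\sigma^2}\prec\frac1L\le g^{-\varepsilon}.$$
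All three assertions of Theorem 1 follow. ∎

## References

- [A] L. Ahlfors, Some remarks on Teichmüller's space of Riemann surfaces, *Ann. of Math.* 74 (1961).
- [BHY] R. Bauerschmidt, J. Huang, H.-T. Yau, Local Kesten–McKay law for random regular graphs, *Comm. Math. Phys.* 369 (2019).
- [CHH] M. Cowling, U. Haagerup, R. Howe, Almost $L^2$ matrix coefficients, *J. Reine Angew. Math.* 387 (1988).
- [GLMST] C. Gilmore, E. Le Masson, T. Sahlsten, J. Thomas, Short geodesic loops and $L^p$ norms of eigenfunctions on large genus random surfaces, *Geom. Funct. Anal.* 31 (2021).
- [HMT] W. Hide, D. Macera, J. Thomas, Spectral gap with polynomial rate for Weil–Petersson random surfaces, arXiv:2508.14874.
- [HY] J. Huang, H.-T. Yau, Spectrum of random $d$-regular graphs up to the edge, *Comm. Pure Appl. Math.* 77 (2024).
- [K] I. Kra, *Automorphic Forms and Kleinian Groups*, Benjamin, 1972.
- [KS] R. Kunze, E. Stein, Uniformly bounded representations and harmonic analysis of the $2\times2$ real unimodular group, *Amer. J. Math.* 82 (1960).
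- [KT] E. Kim, Z. Tao, Polynomial bounds for eigenfunctions and eigenvalues on random covers of hyperbolic surfaces, arXiv:2603.01127.
- [Me] D. Meriaz, Local Weyl law and length-minimising loops on hyperbolic surfaces, arXiv:2607.24060.
- [Mi] M. Mirzakhani, Growth of Weil–Petersson volumes and random hyperbolic surfaces of large genus, *J. Differential Geom.* 94 (2013).
- [Mo] L. Monk, Benjamini–Schramm convergence and spectra of random hyperbolic surfaces of high genus, *Anal. PDE* 15 (2022).
- [N] A. Nevo, Spectral transfer and pointwise ergodic theorems for semi-simple Kazhdan groups, *Math. Res. Lett.* 5 (1998).
- [NWX] X. Nie, Y. Wu, Y. Xue, Large genus asymptotics for lengths of separating closed geodesics on random surfaces, *J. Topol.* 16 (2023).
- [R] Z. Rudnick, GOE statistics on the moduli space of surfaces of large genus, *Geom. Funct. Anal.* 33 (2023).
- [RW] Z. Rudnick, I. Wigman, On the central limit theorem for linear eigenvalue statistics on random surfaces of large genus, *J. Anal. Math.* 151 (2023).
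- [T] A. Tromba, *Teichmüller Theory in Riemannian Geometry*, Birkhäuser, 1992.
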